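# Integer programming in standard form in time $(\log\log n)^{O(n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that solves integer programs $Ax=b$, $x\in\mathbb Z^n_{\ge0}$ in time $(\log\log n)^{O(n)}$ times a polynomial in the input length. The number of equations and the sizes of all numbers are unrestricted. The best previous bound was $(\log n)^{O(n)}$, due to Reis and Rothvoss. The new bound extends to optimization with variable bounds, and to the exact closest vector problem in the $\ell_1$ and $\ell_\infty$ norms.

## 1. Introduction

Knop, Pilipczuk and Wrochna [KPW] study the exact complexity of the standard-form problem
$$Ax=b,\qquad x\in\mathbb Z^n_{\ge 0}.$$
They concentrate on few equations and small coefficients. For bounded variables they ask whether the exponent must be quadratic in the number of equations. Chen, Mao and Zhang [CMZ] have since removed this quadratic dependence.

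We study the same problem with no restriction on $A$ or $b$, as a function of the number $n$ of variables.

**Previous results.** We omit factors polynomial in the input length $|I|$. Lenstra [Le] proved that the problem is polynomial for fixed $n$. Kannan [Ka] obtained time $n^{O(n)}$, and Dadush [Da] obtained $2^{O(n)}n^n$. Reis and Rothvoss [RR] proved the subspace flatness conjecture up to logarithmic factors and obtained $(\log n)^{O(n)}$. Recent work sharpens the flatness bound [LRR] and gives time $2^{O(n)}(\log n)^{2n}$ [AC].

The flatness factor is $\Omega(\log n)$ already for a simplex [KL], so improving it cannot take this method below $(\log n)^{\Omega(n)}$. For standard form with $0\le x\le u$, Dadush, Eisenbrand and Rothvoss [DER] obtained $\prod_i O(1+\log u_i)$. This is again $(\log n)^{O(n)}$ when the bounds are polynomial.

**New results.**

**Theorem 1.** There is a bounded-error randomized algorithm that, given an integer matrix $A$ with $n$ columns and an integer vector $b$, decides whether $Ax=b$ has a solution in $\mathbb Z^n_{\ge0}$ in time
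$$(\log\log n)^{O(n)}\,|I|^{O(1)}.$$

**Corollary 2.** Within the same time bound one can solve:

1. linear optimization over $\{x\in\mathbb Z^n: Ax=b,\ \ell\le x\le u\}$, with arbitrary bounds;
2. integer programs with $n$ variables, $O(n)$ inequalities and any number of equations;
3. the exact closest vector problem in the $\ell_1$ and $\ell_\infty$ norms, for lattices in $\mathbb Q^n$.

Single-exponential algorithms for the exact closest vector problem in some non-Euclidean $\ell_p$ norms appeared recently [AM, KKL]. To our knowledge they do not cover $p=1$ or $p=\infty$.

We do not reach $2^{O(n)}$. Unlike [RR], we also do not handle arbitrarily many inequalities, since each inequality costs a slack variable.

**The idea.** Guess a solution modulo $q=\Theta(\log\log n)$. The average of $q$ lattice points in this residue class is a lattice point. If the points are nonnegative, each is at most $q$ times the average in every coordinate.

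Suppose a search tree with $m$ leaves locates the average. For any distribution on candidate solutions, some leaf receives the average of $q$ independent candidates with probability at least $1/m$. The dilated region of that leaf then contains a *single* candidate with probability at least $m^{-1/q}$. By the minimax theorem, we can guess a good leaf with probability $m^{-1/q}$ instead of $1/m$.

We split the Reis–Rothvoss search into $q$ phases, each with $m=q^{O(n)}$ leaves. All the leaf guesses together then cost only a factor $m$.

We cannot list the candidate solutions. We replace them by strategies in a game, and compute the distribution on leaves by linear programming. The game loses polylogarithmic factors in the geometry, which would cost $(\log n)^{O(n)}$ if charged to volume. We charge them to individual coordinates instead: a coordinate either shrinks by the lost factor or is guessed, once, up to a factor of two. This step is the reason we need standard form.

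**Credit for tools.** Averaging congruent near-solutions comes from [DER]. Lemma 4 is lattice sparsification, as in [Kh, DK, SD]. Lemma 6 uses the dyadic boxes of [EHN, DER]. Lemma 7 is the region-growing argument of Seymour [Se] and Indyk [In].

## 2. Setup

Logarithms are binary, and $\mathrm{poly}$ means $|I|^{O(1)}$. We assume that $n$ exceeds a large constant and that $|I|\le n^n$. Otherwise Kannan's algorithm runs in polynomial time.

**Normal form.** A feasible instance has a solution of polynomial bit length [Pa]. We may therefore add a slack variable and an equation fixing the sum of all variables. We solve the equations over $\mathbb Z$, answering "no" if this is impossible, and substitute $x\mapsto 2x+\mathbf 1$.

This gives a lattice $\Lambda\subseteq\mathbb Z^n$ and a coset $L=x_0+\Lambda$. All points of $L$ have odd coordinates and the same coordinate sum $U\le 2^{\mathrm{poly}}$. A *solution* is a point $x\in L$ with $x\ge0$. Every solution satisfies $\mathbf 1\le x\le U\mathbf 1$.

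**Parameters.** Put
$$K=2^{\lceil 8\log\log n\rceil},\quad q=4\log K,\quad \gamma=\lceil5\log n\rceil,$$
$$r=18\gamma+9,\quad \Delta=3r\gamma,\quad \eta=\frac1{256\Delta}.$$
Thus $K\ge\log^8n$ and $q=\Theta(\log\log n)$, while $\Delta$ and $1/\eta$ are $\Theta(\log^2n)$.

**Classes and order.** A *subspace* always means the span of a sublattice of $\Lambda$, so its vectors have coordinate sum zero. A *$V$-class* is a translate of the subspace $V$. It is a class *of* a set $M$ if it meets $M$. Write
$$x\preceq_V y\quad\text{if}\quad x\le y+v\ \text{ for some }v\in V.$$
This is a preorder on $V$-classes. It respects addition and nonnegative scaling, and it remains valid when $V$ is enlarged.

For $u>0$, let $N(u,V)$ be the number of $V$-classes of $\Lambda$ that meet the box $[-u,u]$. Covering $[-u',u']$ by boxes with side lengths $u_i$ and taking differences gives
$$N(u',V)\le N(u,V)\prod_i\lceil 2u_i'/u_i\rceil. \tag{1}$$
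Our potential is
$$\Psi(u,V)=\log N(u,V)+2\dim V\cdot\log K .$$

**Cited results.** All convex bodies below are projections of rational polytopes with polynomial-size descriptions.

**Fact A** ([DK]). Let $M$ be a coset of a rational lattice in a $d$-dimensional space, $C$ an origin-symmetric convex body, and $t$ a point. In deterministic time $2^{O(d)}\mathrm{poly}$ one can find a point of $M\cap(t+2C)$ or correctly assert that $M\cap(t+C)=\emptyset$.

A lattice that is not of full rank is handled by adding very long basis vectors orthogonal to it.

**Fact B** ([RR, Theorem 4]). Let $\Gamma_0$ be a lattice of rank between $1$ and $n$, and $D$ a convex body in its span. Let $\mu$ be the covering radius, that is, the least number such that every translate of $\mu D$ in the span meets $\Gamma_0$. In randomized time $2^{O(n)}\mathrm{poly}$ one can find an orthogonal projection $\pi$ of some rank $d\ge1$, with kernel spanned by a sublattice, such that
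$$\mu^d\operatorname{vol}(\pi D)\le O(\log^4n)^d\det(\pi\Gamma_0).$$

We also use the Rogers–Shephard inequality $\operatorname{vol}(D-D)\le4^d\operatorname{vol}(D)$ in dimension $d$.

Randomized subroutines are repeated until their error probability is at most $2^{-n^2}$. There are $2^{O(n\log n)}$ calls in total, so we assume that none of them errs.

## 3. Five lemmas

Call $c>0$ *$V$-balanced* if $\sum_i h_i/c_i\le4n$ whenever $h\ge0$ and $h\preceq_Vc$.

**Lemma 3 (centres).** Given $g\succeq_V\mathbf 1$, one can compute in polynomial time a $V$-balanced vector $c\ge\mathbf 1/n$, whose entries are powers of two, with $g\preceq_Vc\preceq_V4g$.

*Proof.* The polytope $Q=(g+V)\cap\mathbb R^n_{\ge0}$ is bounded and contains a point that is at least $\mathbf 1$. Let $z$ maximize $\sum_i\log z_i$ over $Q$. First-order optimality gives $\sum_i h_i/z_i\le n$ for all $h\in Q$. In particular $z\ge\mathbf 1/n$.

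By convex optimization, find powers of two $c_i$ with $z\le c\le4z$. If $0\le h\preceq_Vc$, then $h/4$ lies below a point of $Q$. Hence $\sum_i h_i/c_i\le4n$. ∎

**Lemma 4 (counting and sampling).** Let $\Gamma$ be a lattice of rank $d$, let $C$ be a symmetric convex body in its span, and let $N=|\Gamma\cap C|$. In time $2^{O(d)}\mathrm{poly}$ one can:

- (a) compute $\tilde N$ with $N\le\tilde N\le2^{O(d)}N$;
- (b) given a polytope $X$ with $X-X\subseteq C$, output a random element of $\Gamma\cap X$ or nothing, so that each element has probability at least $2^{-O(d)}/N$.

*Proof.* The case $d=0$ is trivial. A translate of $2C$ is covered by $9^d$ translates of $C/2$, so it contains at most $9^dN$ lattice points.

For a prime $\rho$, let $M$ be the zero set of a uniformly random affine map $\Gamma\to\mathbb F_\rho$. Each point lies in $M$ with probability $1/\rho$. These events are pairwise independent for points incongruent modulo $\rho\Gamma$. Also, if a convex set contains two distinct congruent points, then the segment between them contains $\rho$ pairwise incongruent points.

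(a) Apply Fact A to $M$ and $C$. If $\rho\le N$, then $C$ contains $\rho$ pairwise incongruent points. By inclusion–exclusion, a point is returned with probability at least $1/2$. If $\rho\ge4\cdot9^dN$, a point is returned with probability at most $1/4$. Try primes $\rho\in(2^{j-1},2^j]$ for $j=1,2,\dots$, and output the first with empirical frequency below $3/8$.

(b) Pick $t\in X$ and a prime $\rho$ between $2\cdot9^d\tilde N$ and $4\cdot9^d\tilde N$. The lattice points of $t+2C$ are pairwise incongruent. So any fixed point of $\Gamma\cap X$ is the only point of $M\cap(t+2C)$ with probability at least $1/(2\rho)$. In that case Fact A returns it. Discard outputs outside $X$. ∎

**Lemma 5 (round or project).** Given $V$ and $c\ge\mathbf 1/n$, let $D=\{v\in V:v\ge-c\}$. In time $2^{O(n)}\mathrm{poly}$ one can reach one of two outcomes:

- (i) a correct assertion that every translate of $\frac\eta{16}D$ in $V$ meets $\Lambda$;
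- (ii) a subspace $V'\subset V$ of codimension $d\ge1$ such that at most $K^d$ $V'$-classes of $\Lambda$ meet $6q^2(D-D)$.

In case (ii), $\det(\Lambda\cap V')\le n^{O(d)}\det(\Lambda\cap V)$.

*Proof.* If $V=0$, then (i) holds. Otherwise apply Fact B to $\Lambda\cap V$ and $D$. Let $V'\subset V$ be the kernel of $\pi$, and put $\Gamma=\pi(\Lambda\cap V)$ and $C=6q^2\pi(D-D)$.

The lattice $\Gamma$ has a fundamental domain inside $\mu\,\pi(D-D)$. Therefore
$$|\Gamma\cap C|\le\frac{(6q^2+\mu)^d\,4^d\operatorname{vol}(\pi D)}{\det\Gamma}\le O\big((1+q^2/\mu)\log^4n\big)^d .$$
If $\mu>\eta/16$, this is $O(q^2\log^6n)^d$, so the estimate of Lemma 4(a) is at most $K^d$. Output (ii) if the estimate is at most $K^d$, and (i) otherwise.

In case (ii), every translate of $C/2$ contains at most $K^d$ points of $\Gamma$. Hence $\det\Gamma\ge\operatorname{vol}(C/2)/K^d$. This is at least $n^{-O(d)}$, because $C$ contains a ball of radius $1/n$. Finally, $\det(\Lambda\cap V')=\det(\Lambda\cap V)/\det\Gamma$. ∎

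**Lemma 6 (witness test).** Let $a\in L$, let $c$ be $V$-balanced, and let $t$ be a vector. There is a deterministic test, running in time $q^{O(n)}\mathrm{poly}$, that either fails or finds $y\in a+q\Lambda$ with $y\succeq_Vt$. It succeeds if some $x\in a+q\Lambda$ satisfies
$$c/K\preceq_Vx-t\preceq_VKc.$$

*Proof.* Given such an $x$, choose $h\in x-t+V$ with $h\ge c/K$. Balancedness gives $\sum_i h_i/c_i\le4Kn$. By concavity, the nonnegative integers $j_i=\lfloor\log(Kh_i/c_i)\rfloor$ have sum at most $n\log(4K^2)$. There are only $q^{O(n)}$ such vectors $j$.

For each of them, apply Fact A in $\mathbb R^n/V$ to the coset $a+q\Lambda$ and the box
$$t+\prod_i\,[\,2^{j_i}c_i/K,\ 2^{j_i+1}c_i/K\,].$$
For the correct $j$, the box meets $x+V$. Doubling any of these boxes about its centre keeps it inside $t+\mathbb R^n_{\ge0}$. ∎

**Lemma 7 (covers).** Let $S$ be a pseudometric space with at most $2^{n^2}$ points, and let $\lambda>0$. In time polynomial in $|S|$ one can deterministically compute *pieces* $(z_j,S_j)$, with $z_j\in S_j\subseteq S$, such that:

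- every point of $S_j$ is within distance $\gamma\lambda$ of the *centre* $z_j$;
- every nonempty subset of diameter at most $\lambda$ lies in some $S_j$;
- $\sum_j|S_j|^2\le|S|^2$.

We call this the *$\lambda$-cover* of $S$.

*Proof.* Pick $z\in S$. Let $B_i$ be the ball of radius $i\lambda$ about $z$, and let $m_i=|B_i|/|S|$. We claim that some $i<\gamma$ satisfies
$$m_{i+1}^2+(1-m_i)^2\le1.$$
If this fails at $i$, then $m_{i+1}>\sqrt{m_i}$ and $1-m_{i+1}<(1-m_i)^2$. Put $t=\lceil\log\log(2|S|)\rceil$. After $t$ failures we have $m_t\ge1/2$. After $t$ more we have $1-m_{2t}<1/|S|$, so $m_{2t}=1$. The inequality then holds at $i=2t<\gamma$.

Output $(z,B_{i+1})$ and recurse on $S\setminus B_i$. A set of diameter at most $\lambda$ either lies in $B_{i+1}$ or avoids $B_i$. The bound on the sum of squares follows by induction. ∎

## 4. One phase

**Proposition 8.** There are a bound $Z=q^{O(n)}\mathrm{poly}$ and a procedure with running time $q^{O(n)}\mathrm{poly}$ as follows. Its input is $a\in L$, a subspace $V_0$, and vectors $\mathbf 1\le\ell\le u\le U\mathbf 1$. It does one of three things:

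- it correctly reports that a solution exists;
- it outputs a random pair $(\omega,V)$ with $\ell\le\omega\le u$ and $\Psi(\omega,V)\le\Psi(u,V_0)-4n$;
- it gives up.

If $x\in a+q\Lambda$ and $\ell\le x\le u$, then with probability at least $Z^{-1/q}$ the procedure reports a solution or outputs a pair with $\sum_i x_i/\omega_i\le Kn$.

This section proves the proposition. Put $N_0=N(u,V_0)$ and $L'=x_0+\frac1q\Lambda$. The construction uses two initial lists:

- $P_0$, a list of $V_0$-classes of $L$ that meet $[-2u,2u]$;
- $S_0$, a list of $V_0$-classes of $L'$ that meet $[-3u,3u]$.

Both have size $q^{O(n)}\mathrm{poly}$. We choose them in Section 4.3.

### 4.1 The tree

Each node $\alpha$ carries a subspace $V_\alpha$, a vector $c_\alpha>0$, and a list $S_\alpha$ of $V_\alpha$-classes of $L'$. The root carries $(V_0,3u,S_0)$. Write $\preceq_\alpha$ for $\preceq_{V_\alpha}$, and define
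$$w_\alpha=\ell+\eta c_\alpha,\qquad \|x\|_\alpha=\min\{\lambda\ge0:-\lambda w_\alpha\preceq_\alpha x\preceq_\alpha\lambda w_\alpha\}.$$
Distances and covers at $\alpha$ refer to this seminorm. We omit subscripts when the node is clear.

The subspaces decrease along each path from the root. An *epoch* is a maximal part of a path on which the subspace is constant. Its nodes have *ages* $0,1,2,\dots$. Let $\hat\alpha$ be the last node of the epoch before that of $\alpha$, and set
$$\omega_\alpha=\min(u,\ w_\alpha,\ w_{\hat\alpha})$$
coordinatewise. In the first epoch, omit the third term. Note that $\ell\le\omega_\alpha\le u$.

Lemma 4(a) estimates $\Psi$ up to an additive $O(n)$. So for an absolute constant $\kappa$ we can declare nodes to be **leaves** in such a way that
$$\begin{aligned}\Psi(\omega_\alpha,V_\alpha)&\le\Psi(u,V_0)-4n&&\text{at leaves},\\ \Psi(\omega_\alpha,V_\alpha)&\ge\Psi(u,V_0)-\kappa n&&\text{at all other nodes}.\end{aligned}\tag{2}$$
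Leaves have no children, and the word "leaf" refers only to these nodes.

Let $T=\lceil\log(n^3U)\rceil$. A non-leaf node with data $(V,c,S)$ has one of three types.

**Branching node.** Its age is less than $T$. Compute the $2r$-cover of $S$. For each piece $(z,S')$ with $z\succeq-2\Delta w$, apply Lemma 3 to $z+3\Delta w$ to obtain $c'$. Create a child $(V,c',S')$. Thus $c'$ is balanced and
$$\Delta w\preceq z+3\Delta w\preceq c'\preceq4(z+3\Delta w).\tag{3}$$

**Rounding node.** Its age is $T$, and Lemma 5 applied to $(V,c)$ gives outcome (i). It has no children.

**Lifting node.** Its age is $T$, and Lemma 5 gives a subspace $V'$. Define the symmetric polytope
$$Y=\{h-h':\ h,h'\ge0,\ \ h\preceq_Vc,\ \ h'\preceq_Vc\}.$$
The node has one child, $(V',\,12qn\,c,\,S')$. The list $S'$ consists of all $V'$-classes of $L'$ that lie in a member of $S$ and meet $3qY$.

Rounding and lifting nodes are children of branching nodes. So at these nodes $c$ is balanced, and (3) gives $\ell\preceq c$ and hence $w\preceq2c$.

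### 4.2 Properties of the tree

First,
$$z\preceq_\alpha c_\alpha\qquad\text{for all }z\in S_\alpha.\tag{4}$$
This holds at the root. It holds after branching by (3), because pieces have radius at most $2r\gamma\le\Delta$. It holds after lifting because, by balancedness, every point of $Y$ is at most $4nc$.

Second,
$$2^{-T}c_\alpha\le\mathbf 1\le\ell\qquad\text{if $\alpha$ has age }0.\tag{5}$$
This also holds at the root. Let $\sigma$ denote the coordinate sum. By (3), a branching step gives $\sigma(c')\le4U+12\Delta nU+\frac12\sigma(c)$. So if (5) holds at the start of an epoch, then $\sigma(c)\le33\Delta nU$ at age $T$. The next epoch then starts with entries at most $12qn\cdot33\Delta nU\le n^3U$.

**Lemma 9.** If $\beta$ equals $\alpha$ or is a descendant of $\alpha$, then $\omega_\beta\preceq_\alpha9w_\alpha$. Consequently, every $\xi\in[-\omega_\beta,\omega_\beta]$ has $\|\xi\|_\alpha\le9$, and lies in $18Y_\alpha$ if $\alpha$ is a lifting node.

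*Proof.* Consider the nodes of one epoch on the path from $\alpha$ to $\beta$. Let their vectors be $c_0,c_1,\dots$, and put $w_j=\ell+\eta c_j$. Every centre used there lies in a member of $S_\alpha$. So (3) and (4) give
$$c_{j+1}\preceq_\alpha4c_\alpha+12\Delta\ell+\tfrac12c_j,$$
and therefore
$$c_j\preceq_\alpha8c_\alpha+24\Delta\ell+2^{-j}c_0.$$
In the epoch of $\alpha$ we have $c_0=c_\alpha$, so $w_j\preceq_\alpha9w_\alpha$ for every $j$. In a later epoch, (5) gives the same conclusion for $j=T$.

If $\beta$ is in the epoch of $\alpha$, use $\omega_\beta\le w_\beta$. Otherwise use $\omega_\beta\le w_{\hat\beta}$. For the last assertion, split $\xi$ into its positive and negative parts and use $w_\alpha\preceq_\alpha2c_\alpha$. ∎

Define
$$k_\alpha=\dim V_0-\dim V_\alpha,\qquad \Lambda_\alpha=\Lambda\cap\big([-\omega_\alpha,\omega_\alpha]+V_\alpha\big).$$

**Lemma 10.**

- (a) Consider a lifting node with $d=\dim V-\dim V'$, and a translate $M$ of $\frac1q\Lambda$. Each $V$-class contains at most $K^d$ $V'$-classes of $M$ that meet $3qY$.
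- (b) If $\alpha$ is not a leaf, then $K^{k_\alpha}\le2^{\kappa n}$, and $\Lambda_\alpha$ meets at least $2^{-\kappa n}N_0$ different $V_0$-classes.

*Proof.* (a) Let $X$ be the intersection of the $V$-class with $3qY$. A difference of two points of $X$ has the form $h-h'\in V$, where $h,h'\ge0$ and $h\preceq_V6qc$. Choose $e\ge0$ with $h+e\in6qc+V$. Then both $h+e-6qc$ and $h'+e-6qc$ lie in $6qD$. Hence $X-X\subseteq6q(D-D)$. Scale by $q$ and apply Lemma 5(ii).

(b) Suppose $\Lambda_\alpha$ meets $N'$ different $V_0$-classes. Then $N'\le N_0$, since $\omega_\alpha\le u$. By Lemma 9, the box $[-\omega_\alpha,\omega_\alpha]$ lies in $3qY$ for every lifting ancestor. Repeated use of (a) gives $N(\omega_\alpha,V_\alpha)\le K^{k_\alpha}N'$.

On the other hand, (2) gives $N(\omega_\alpha,V_\alpha)\ge2^{-\kappa n}K^{2k_\alpha}N_0$. Thus
$$N_0\ge N'\ge2^{-\kappa n}K^{k_\alpha}N_0,$$
which proves both claims. ∎

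**Size.** By Lemmas 7 and 10(a), the sum of $|S_\alpha|^2K^{-2k_\alpha}$ over the nodes at any fixed depth is at most $|S_0|^2$. Each child of a branching node contributes at least $2^{-2\kappa n}$ to this sum. Every other node is the root or the only child of such a node. The depth is at most $(n+1)(T+1)$. So the tree has $q^{O(n)}\mathrm{poly}$ nodes.

Lists at non-leaves have size at most $2^{\kappa n}|S_0|\le2^{n^2}$, as Lemma 7 requires. We compute a lifted list only when the child is not a leaf. In that case $K^d\le2^{\kappa n}$, and repeated use of Lemma 4(b) finds all lifts of a class in time $2^{O(n)}\mathrm{poly}$.

**Encoding lengths.** Away from the root, the entries of $c_\alpha$ are powers of two, possibly multiplied by $12qn$. They lie between $1/n$ and $n^{O(1)}U$.

All subspaces, in all phases, arise from $\operatorname{span}\Lambda$ through Lemma 5. They satisfy $\det(\Lambda\cap V)\le n^{O(n)}\det\Lambda$, so they have reduced bases of polynomial length. Every listed class meets a box of size $2^{\mathrm{poly}}$, so it has a representative of polynomial length. None of these bounds depends on the choice of $P_0$ and $S_0$.

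### 4.3 The initial lists

We choose the lists so that the following hold for every non-leaf $\alpha$.

- **(H1)** For every $x\in L\cap[-u,u]$, some point of $x+\Lambda_\alpha$ has its $V_0$-class in $P_0$.
- **(H2)** For every $s\in L'$ whose $V_0$-class meets $[-2u,2u]$, some point of $s+\Lambda_\alpha$ has its $V_0$-class in $S_0$.

By Lemma 4(b) and (1), we can sample so that each class eligible for a list appears with probability at least $q^{-O(n)}/N_0$. Each requirement above asks us to hit a set of eligible classes. By Lemma 10(b), this set has at least $2^{-\kappa n}N_0$ members.

Each such set is determined by a $V_0$-class, a vector $\omega$ and a subspace, all of polynomial length. So there are only $2^{\mathrm{poly}}$ possible sets, whatever tree results. By a union bound, $q^{O(n)}\mathrm{poly}$ independent samples hit all of those that have the stated size, except with probability $2^{-n^2}$.

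### 4.4 The game

A *position* is a pair $(\alpha,P)$, where $P$ is a list of $V_\alpha$-classes of $L$. A single player starts at the root with the list $P_0$. The rules are as follows.

- **At a branching node,** the player chooses a piece $(p,P')$ of the $18$-cover of $P$ with $p\succeq-\Delta w$. Play continues at $(\beta,P')$ for *every* child $\beta$ with $p\preceq qc_\beta$. There may be no such child.
- **At a rounding node,** the player again chooses a piece of the $18$-cover with centre $p\succeq-\Delta w$. In addition, the test of Lemma 6 must succeed for
$$t(p)=\eta\,(p+6\Delta w-c/16).$$
- **At a lifting node,** play continues at the child. The new list consists of the $V'$-classes of $L$ that lie in a member of $P$ and meet $2qY$.
- **At a leaf,** play stops.

A *strategy* specifies a legal choice at every position that arises and requires one. It reaches each node in at most one position.

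The sum-of-squares bound applies to the player's lists as well. So each node has at most $2^{2\kappa n}|P_0|^2$ positions, and the whole game can be built in time $q^{O(n)}\mathrm{poly}$.

**Lemma 11 (a solution gives a strategy).** Let $x\in a+q\Lambda$ with $\ell\le x\le u$. There is a strategy such that every leaf $\alpha$ it reaches satisfies $\sum_i x_i/\omega_{\alpha,i}\le Kn$.

*Proof.* The player chooses a piece containing all members of $P$ within distance $9$ of $x$. We prove two statements by induction on the depth of a reached node $\alpha$:

1. If $\alpha$ is a child of a branching node, then $x\preceq_\alpha(q+1)c_\alpha$.
2. If $\alpha$ is not a leaf, then the player's list has a member within distance $1$ of $x$.

For statement 2, take $y\in x+\Lambda_\alpha$ from (H1). Write $y\in x+\xi+V_\alpha$ with $\xi\in[-\omega_\alpha,\omega_\alpha]$. At each branching ancestor, $y$ is within distance $9$ of $x$ by Lemma 9, so its class is retained. At each lifting ancestor, statement 1 and Lemma 9 give
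$$x+\xi\in(q+19)Y\subseteq2qY,$$
so its class is again retained. Finally, $\|y-x\|_\alpha\le1$.

It follows that the required piece exists, and that its centre satisfies $\|p-x\|\le18\gamma+1\le\Delta$. Since $x\ge0$, we get $p\succeq-\Delta w$. If play continues from a branching node to its child $\beta$, then (3) gives
$$x\preceq p+\Delta w\preceq(q+1)c_\beta.$$
This proves statement 1.

Now consider a rounding node. Combining $x\ge\ell$ with $x\succeq p-\Delta w$ gives $x\succeq(1-\eta)\ell+\eta(p-\Delta w)$. Hence
$$x-t(p)\ \succeq\ (1-\eta-7\eta\Delta)\,\ell+\eta\left(\tfrac1{16}-7\eta\Delta\right)c\ \succeq\ \tfrac\eta{32}c\ \succeq\ c/K .$$
Also $t(p)\succeq-c$, so $x-t(p)\preceq(q+2)c\preceq Kc$. The test therefore succeeds, and all choices are legal.

Every reached node satisfies $\sum_i x_i/c_i\le4n(q+1)$. This is clear at the root. After branching it follows from statement 1 and balancedness, and lifting only increases $c$. Therefore
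$$\sum_i x_i/\omega_{\alpha,i}\le n+8n(q+1)/\eta\le Kn.\qquad∎$$

**Lemma 12 (averaging strategies).** If $q$ strategies have no leaf that all of them reach, then a solution exists.

*Proof.* We construct a path from the root that all $q$ strategies follow. At a branching or rounding node $\alpha$ on the path, let $p_1,\dots,p_q\in L$ represent the centres they choose. Put
$$s_\alpha=\frac1q\sum_i p_i\in L'.$$
At a branching node, we select a piece of the $2r$-cover of $S_\alpha$ that contains all members within distance $r$ of $s_\alpha$. We then go to the corresponding child. At a lifting node, we go to the only child. We check by induction that these steps are possible.

*The piece exists.* Let $\beta$ be a branching or rounding node on the path. A centre chosen at $\beta$ lies in a member of each earlier list of the same strategy. By convexity, $s_\beta$ has three properties:

- its $V_0$-class meets $[-2u,2u]$;
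- at each lifting ancestor, its $V'$-class meets $2qY$;
- at each branching ancestor $\alpha$, $\|s_\beta-s_\alpha\|_\alpha\le18\gamma$.

Take $y\in s_\beta+\Lambda_\beta$ from (H2), and apply Lemma 9. At each lifting ancestor, the $V'$-class of $y$ meets $(2q+18)Y\subseteq3qY$. At each branching ancestor $\alpha$, we have $\|y-s_\alpha\|_\alpha\le18\gamma+9=r$. So the class of $y$ is in every list along the path, including $S_\beta$. Since $\|y-s_\beta\|_\beta\le1$, the required piece exists if $\beta$ is a branching node.

Moreover, let $\alpha$ be any branching node on the path up to and including $\beta$. Let $z_\alpha$ be the centre of the piece selected there. That piece contains the class of $y$, so
$$\|z_\alpha-s_\beta\|_\alpha\le2r\gamma+9\le\Delta.\tag{6}$$

*The child exists and all strategies reach it.* At a branching node, every $p_i\succeq-\Delta w$, so $s\succeq-\Delta w$. By (6), $z\succeq-2\Delta w$, so the child was created. By (3) and (6),
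$$p_i=qs-\sum_{j\ne i}p_j\ \preceq\ q(s+\Delta w)\ \preceq\ q(z+2\Delta w)\ \preceq\ qc'.$$
Hence every strategy continues to this child.

*The end of the path.* By assumption the path does not end at a leaf, so it ends at a rounding node. Let $V,c,w,s$ be the data there. Let $c_0,\dots,c_T=c$ be the vectors of the last epoch, and put $w_j=\ell+\eta c_j$. By (3) and (6),
$$c_{j+1}\preceq4s+16\Delta w_j\preceq4(s+\Delta w)+16\Delta\ell+\tfrac12c_j .$$
Since $s+\Delta w\succeq0$, iterating and using (5) gives
$$c\preceq8(s+\Delta w)+32\Delta\ell+\ell\preceq8(s+6\Delta w).$$

Each strategy passed the witness test. So there are $y_i\in a+q\Lambda$ with $y_i\succeq t(p_i)$. Their average $\bar y$ lies in $a+\Lambda=L$, and
$$\bar y\succeq\eta\,(s+6\Delta w-c/16)\succeq\tfrac\eta{16}c.$$
Choose $v\in V$ with $\bar y+v\ge\frac\eta{16}c$. By Lemma 5(i), there is $\lambda\in\Lambda\cap(v+\frac\eta{16}D)$. Then $\bar y+\lambda\in L$ and $\bar y+\lambda\ge0$. ∎

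### 4.5 Choosing a leaf

By backward induction, delete all positions and choices that cannot be extended to a strategy. If the starting position is deleted, give up. By Lemma 11, this does not happen when a point $x$ as in Proposition 8 exists.

Let $m$ be the number of leaves. If $m=0$, report that a solution exists. This is correct by Lemma 12.

Otherwise, let $R(\tau)$ be the set of leaves reached by a strategy $\tau$, and compute
$$\theta=\max_\nu\ \min_\tau\ \nu(R(\tau)),$$
where $\nu$ ranges over probability distributions on the leaves.

This is a linear program of size $q^{O(n)}\mathrm{poly}$. Besides $\nu$, it has a variable $f$ for each remaining position. At a leaf $\alpha$, require $f\le\nu(\alpha)$. At any other position, require for each remaining move that $f$ is at most the sum of $f$ over the resulting positions. An empty sum is zero. Maximize $f$ at the starting position.

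**If $\theta<m^{-1/q}$,** report that a solution exists. To see that this is correct, apply the minimax theorem. It gives a distribution on strategies under which every leaf is reached with probability at most $\theta$. Then $q$ independent strategies share a leaf with probability at most $m\theta^q<1$, and Lemma 12 applies.

**If $\theta\ge m^{-1/q}$,** sample a leaf $\alpha$ from an optimal $\nu$ and output $(\omega_\alpha,V_\alpha)$. The potential drops by (2). With probability at least $m^{-1/q}$, the leaf is reached by the strategy of Lemma 11.

Taking $Z$ to be our bound on the number of nodes proves Proposition 8. ∎

## 5. The algorithm

*Proof of Theorem 1.* We describe one trial. Choose $a$ uniformly from representatives of $L$ modulo $q\Lambda$. Set $\ell=\mathbf 1$, $u=U\mathbf 1$ and $V=\operatorname{span}\Lambda$. We also maintain a set $F$ of *frozen* coordinates, initially empty, on which $u_i\le2\ell_i$. Repeat the following at most $q$ times.

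1. Run Proposition 8 on $(a,V,\ell,u)$. If it reports a solution, answer "yes". If it gives up, end the trial. Otherwise it returns $\omega$ and a new $V$.
2. Choose $f\in\{0,\dots,n-|F|\}$ uniformly. Choose a uniform set $J$ of $f$ coordinates outside $F$. Choose a uniform vector $(j_i)_{i\in J}$ of nonnegative integers with sum at most $f\log(Kn/f)$.
3. For $i\in J$, set $\ell_i=2^{j_i}\omega_i$ and $u_i=\min(U,2\ell_i)$. End the trial if some $\ell_i>U$. For $i\notin F\cup J$, set $u_i=\omega_i$. Add $J$ to $F$.

An answer "yes" is correct by Proposition 8. Now fix a solution $x$. Call a trial *good* if $x\in a+q\Lambda$ and, in every iteration that does not answer "yes", the following hold:

- step 1 returns $\omega$ with $\sum_i x_i/\omega_i\le Kn$;
- $J=\{i\notin F:x_i>\omega_i\}$;
- $j_i=\lfloor\log(x_i/\omega_i)\rfloor$ for all $i\in J$.

By concavity, the first condition implies that these $j_i$ obey the bound in step 2. A good trial maintains $\ell\le x\le u$.

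**A good trial answers "yes".** Consider the potential
$$\Phi=\Psi(u,V)+(n-|F|)\log K.$$
It is nonnegative, and initially at most $3n\log K$.

After step 3, we have $u_i\le2\omega_i$ for $i\notin J$ and $u_i\le2^{j_i+1}\omega_i$ for $i\in J$. By (1), the updated $u$ satisfies
$$\Psi(u,V)\le\Psi(\omega,V)+2n+f\log(Kn/f)\le\Psi(\omega,V)+3n+f\log K.$$
Step 1 lowered $\Psi$ by at least $4n$, and $|F|$ grew by $f$. So each completed iteration lowers $\Phi$ by at least $n$. At most $3\log K<q$ iterations can be completed, so the trial answers "yes".

**Probability of a good trial.** The choice of $a$ is correct with probability at least $q^{-n}$. Each execution of step 1 succeeds with conditional probability at least $Z^{-1/q}$. Together these executions contribute a factor at least $1/Z$.

For a given $f\ge1$, the number of choices in step 2 is at most
$$\left(\frac{en}f\right)^f\left(e\log\frac{2Kn}f\right)^f\le(e^2q)^f\left(\frac nf\right)^{2f}\le(e^2q^3)^f\,e^{2n/q}.$$
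The last inequality uses $(n/(qf))^f\le e^{n/q}$, and the final bound also holds for $f=0$.

There are at most $q$ iterations. Their values of $f$ sum to at most $n$, because a coordinate is frozen only once. So all executions of step 2 together contribute a factor at least
$$(n+1)^{-q}(e^4q^3)^{-n}.$$

A trial is therefore good with probability at least $q^{-O(n)}/Z$, and it takes time $q^{O(n)}\mathrm{poly}$. Run $q^{O(n)}Z$ independent trials, and answer "no" if none answers "yes". Since $q=O(\log\log n)$, the theorem follows. ∎

*Proof of Corollary 2.* Write each free variable as a difference of two nonnegative variables, and give each bound or inequality a slack variable. This leaves $O(n)$ variables. A feasible integer program is unbounded exactly when its linear relaxation is unbounded. Otherwise, binary search on the objective and then on the coordinates finds an optimum with polynomially many calls to Theorem 1, each amplified by repetition. This proves parts 1 and 2.

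For part 3, scale the basis $B$ and the target $t$ to be integral. For $\ell_1$, minimize $\sum_i y_i$ subject to $-y\le Bz-t\le y$, over integer vectors $y,z$. For $\ell_\infty$, also require all $y_i$ to be equal. Both programs fall under part 2. ∎
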